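# Perpetual energy localization in odd periodic Fermi–Pasta–Ulam chains: from small to large energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Manevitch and Smirnov predicted, from averaged two-mode equations, that the periodic β-FPU chain confines energy to one of its parts at energies of order 1/(βN). We prove confinement for the exact chain and for all times when the number of particles N ≥ 5 is odd. For all but finitely many energies E, the energy surface contains a set of positive measure filled with invariant tori. On these tori the energy stays exponentially localized around one bond, on a length of order 1 + 1/(βE). This length is optimal for βE ≥ (log N)/N. In particular, an odd chain is non-ergodic at low, intermediate and high energies alike, apart from finitely many possible exceptions.

### Introduction

Whether a homogeneous nonlinear chain can keep its vibration energy in one place is a basic question of lattice dynamics. Manevitch and Smirnov [1, 2] studied it for the periodic β-FPU chain by means of the Limiting Phase Trajectory (LPT). For even N they retained the π-mode and its nearest neighbours, averaged over the fast time, and found that energy exchange between the halves of the chain stops at E = 16π²/(27βN). This conclusion concerns a truncated system, derived for times of order N². Rigorous envelope approximations [3] also hold only for finite times.

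Exact localized motions are known in the form of discrete breathers [4–7] and of band-edge modes of finite lattices [8]. They are periodic orbits and have measure zero. KAM theory gives invariant sets of positive measure [9, 10], but to our knowledge only below a small energy depending on N, and with tori built on extended waves (see the survey [11]). At higher energies the chain is commonly expected to thermalize [12].

Two questions remain. (1) At which energies does the exact chain confine energy forever, with positive probability? (2) How large is the confining region?

We answer them for the chain

$$H=\sum_{j}\Big(\frac{p_j^2}{2}+\frac{r_j^2}{2}+\frac{\beta r_j^4}{4}\Big),\qquad r_j=q_{j+1}-q_j,\qquad \beta>0,$$

with N = 2m+1 ≥ 5 particles on a ring and the centre of mass at rest. Number the bonds by |j| ≤ m and define the bond energies

$$e_j=\tfrac14(p_j^2+p_{j+1}^2)+\tfrac12r_j^2+\tfrac\beta4r_j^4 .$$

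**Theorem A.** *There are absolute constants C, c > 0 with the following property. For every odd N ≥ 5 and every E > 0 outside a finite set, the surface H = E contains a set of positive Liouville measure filled with invariant (N−1)-dimensional tori. On this set, at all times,*

$$e_j>e_k\quad\text{whenever }|j|<|k|\le m, \tag{1}$$

$$\sum_{|j|\ge L}e_j\le C\,E\,e^{-cL\min(1,\beta E)}\quad\text{for all }L\ge0. \tag{2}$$

**Theorem B.** *Let N ≥ 5 be odd and ℓ ≥ 1. Suppose that a motion of energy E > 0 satisfies $\sum_{|j|\ge L}e_j\le C_0Ee^{-L/\ell}$ for all L and all times. Then*

$$\ell\ge c_0\min\{1/(\beta E),\ N/\log N\},$$

*where c₀ > 0 depends only on C₀.*

By (1), the larger part of the energy never leaves one half of the ring, so confinement has no energy threshold for odd N. By (2), in a long chain nearly all the energy stays in an arbitrarily small fraction of the ring once βEN is large. The N shifts of the invariant set are disjoint, so the flow is not ergodic.

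The proof follows one nonlinear normal mode (NNM) from zero to infinite energy. We show that it never bifurcates within its symmetry class, and check the KAM conditions at the two ends of the branch. Analyticity carries them to the energies in between.

Several ideas come from earlier work:

- positivity of Fourier coefficients of ground states [13];
- uniqueness by continuation of nondegenerate solutions [14];
- Bott's index count [15], which underlies the elliptic orbits of even convex Hamiltonians found in [16];
- separation of variables in the purely quartic chain [5, 7];
- the fourth-order normal form [9].

## 1. The highest nonlinear normal mode of the odd chain

### Envelope variables.

After rescaling we take β = 1. Put $s_j=(-1)^jr_j$. Since N is odd, $s_{j+N}=-s_j$, and

$$\ddot s=-K(s+s^3),\qquad (Ky)_j=y_{j-1}+2y_j+y_{j+1}.$$

Antiperiodic sequences have expansions $y_j=\sum_a\hat y_ae^{i\pi aj/N}$ over odd a modulo 2N. The operator K multiplies $\hat y_a$ by $\omega_a^2$, where $\omega_a=2\cos(\pi a/2N)$. The condition $\sum r_j=0$ places s in the space $\mathcal X$ spanned by the modes $a=\pm1,\pm3,\dots,\pm(N-2)$. The kinetic energy is $\frac12\langle\dot s,K^{-1}\dot s\rangle$, where ⟨·,·⟩ is the sum over one period.

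We seek motions $s(t)=\Omega u(\Omega t)$ with

$$\ddot u=-K(\mu u+u^3),\qquad u(0)=0,\quad \dot u(\pi/2)=0,\qquad \mu=\Omega^{-2}. \tag{3}$$

Reflections in time extend u to a solution with $u(t+\pi)=-u(t)$. We also allow μ = 0. The words "even" and "odd" refer to j → −j. Time integrals are over [0, π/2] unless stated otherwise.

Let $\mathcal C$ be the cone of even $y\in\mathcal X$ such that

$$y_j-y_{j+1}\ge0\quad(0\le j\le m),\qquad \hat y_a\ge0\quad\text{for all }a.$$

Since $y_{m+1}=-y_m$, such sequences satisfy $y_0\ge\dots\ge y_m\ge0$. The operator K acts on these differences by a tridiagonal matrix with positive entries. Hence $y\mapsto K(\mu y+y^3)$ preserves $\mathcal C$ for μ ≥ 0. We call a nonzero solution of (3) with values in $\mathcal C$ *admissible*.

For an admissible solution, each function $u_j-u_{j+1}$ and $\hat u_a$ is concave in t. It therefore either vanishes identically, or is positive on (0, π/2] with positive initial slope. The first case never occurs:

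- A nonzero difference forces its neighbours to be nonzero.
- Then $\hat u_1=N^{-1}\sum_{|j|\le m} u_j\cos(\pi j/N)>0$.
- Finally, $-\ddot{\hat u}_{a+2}\ge\omega_{a+2}^2\hat u_1^2\hat u_a$ for 1 ≤ a ≤ N−4.

Thus admissibility is an open property among even solutions.

### The second variation.

Fix an admissible solution. Put $W_j=\mu+3u_j^2$ and

$$Q(y)=\int\Big(\langle\dot y,K^{-1}\dot y\rangle-\sum_jW_jy_j^2\Big)dt .$$

We say that y is of *sine type* if y(0) = 0, and of *cosine type* if y(π/2) = 0. We establish three properties.

**(a)** *On functions of cosine type, Q ≥ 0, and the kernel is spanned by $\dot u$.*

The Fourier coefficients of u² are nonnegative, and the one coupling a to a+2 is positive. By the Perron–Frobenius argument, the lowest eigenvalue of Q is simple, and its eigenfunction has positive Fourier coefficients. The function $\dot u$ solves the variational equation and has nonnegative Fourier coefficients. So it is that eigenfunction.

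**(b)** *On odd functions of sine type, Q > 0.*

It suffices to consider smooth y. Write $\hat y_a=i\hat u_a\psi_a$ with real $\psi_a=-\psi_{-a}$. Integration by parts, equation (3) and symmetrization give

$$\frac{Q(y)}N=\int\Big[\sum_a\frac{\hat u_a^2\dot\psi_a^2}{\omega_a^2}+\frac14\sum_{a+b+c+d\equiv0}\hat u_a\hat u_b\hat u_c\hat u_d\,(\psi_a+\psi_b+\psi_c+\psi_d)^2\Big]dt, \tag{4}$$

where the congruence is modulo 2N. Suppose that (4) vanishes. The quadruples (a, 1, 1, −a−2) give $\psi_a=a\psi_1$. The quadruple (N−2, N−2, 3, 1), available because N ≥ 5, then gives $2N\psi_1=0$. Hence y = 0.

**(c)** *On even functions of sine type, Q has exactly one negative direction and no kernel.*

An even y can be written as $y_j=\xi_j+\xi_{j+1}$ with ξ antiperiodic, $\xi_{1-j}=\xi_j$ and $\xi_{m+1}=0$. Then

$$\tfrac12Q(y)=P(\xi)-2\int W_0\xi_1^2,\qquad P(\xi)=\int\sum_{j=1}^m\big[\dot\xi_j^2-W_j(\xi_j+\xi_{j+1})^2\big].$$

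Extending $\xi_1,\dots,\xi_m$ instead by $\xi_{1-j}=-\xi_j$ gives an odd function $y'$ with $Q(y')\le2P(\xi)$. By (b), P > 0 on nonzero ξ of sine type.

Now impose the single constraint $\xi_1(\pi/2)=0$ and define

$$\zeta(t)=\max_{[0,t]}|\xi_1|,\qquad \eta(t)=\max_{[t,\pi/2]}|\xi_1| .$$

The function ζ is of sine type and η is of cosine type. Their derivatives are bounded by $|\dot\xi_1|$ and are supported on opposite sides of a maximum point of $|\xi_1|$. So $\int\dot\xi_1^2\ge\int\dot\zeta^2+\int\dot\eta^2$. Since $W_j\ge0$, it follows that

$$\tfrac12Q(y)\ge P(\zeta,|\xi_2|,\dots,|\xi_m|)+\int(\dot\eta^2-2W_0\eta^2).$$

The first term is positive for y ≠ 0. The second is nonnegative by (a), applied to ξ = (η, 0, …, 0). Thus Q is positive on a hyperplane. Since $Q(u)=-2\int\sum u_j^4<0$, property (c) follows.

### Continuation to all energies.

Let $\mu_1=\omega_1^{-2}$. By bifurcation from a simple eigenvalue [17], the small nonzero even solutions near μ₁ form one analytic curve,

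$$u_j=2\epsilon\sin t\,\cos\frac{\pi j}N+O(\epsilon^3),\qquad \mu=\mu_1-\tfrac94\epsilon^2+O(\epsilon^4). \tag{5}$$

Here u is odd in ε. For |a| ≥ 3 we have $\hat u_a=(-\omega_a^{-2}\partial_t^2-\mu)^{-1}\widehat{(u^3)}_a$. Given $\hat u_{\pm1}$, this is a contraction, and its resolvents preserve positivity. Hence (5) is admissible for small ε > 0. Induction on |a| gives

$$\hat u_a(t)\asymp\epsilon^{|a|}\sin t, \tag{6}$$

with constants depending on N.

For any admissible solution put $U_j=u_j(\pi/2)$ and $v_j=\int u_j\sin t\,dt$. Concavity gives $2tU_j/\pi\le u_j\le U_j$, and therefore $2U_j/\pi\le v_j\le U_j$ for |j| ≤ m. Testing (3) with sin t gives

$$v=K\int(\mu u+u^3)\sin t\,dt. \tag{7}$$

By Jensen's inequality, $v_0\ge v_0^3$, so $U_0\le\pi/2$. Testing (3) with $K^{-1}u$ gives $U_0^2\ge\mu_1-\mu$.

Thus the admissible solutions over a compact subset of [0, μ₁) form a compact set. By (c) and the implicit function theorem, they form a finite analytic covering of [0, μ₁). The component a = 1 of (7) shows that there is no admissible solution at μ₁. So every sheet tends to zero as μ → μ₁ and coincides with (5).

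We conclude that *for each μ in [0, μ₁) there is exactly one admissible solution, and it depends analytically on μ, including at μ = 0.*

Its energy is $E=\mu^{-2}\mathcal E$, where $\mathcal E=\sum(\mu U_j^2/2+U_j^4/4)$. As Ω increases from ω₁, the energy runs from 0 to ∞, and dE/dΩ > 0 near both ends. Hence E has finitely many critical values. Every other positive value is attained at a point where dE/dΩ > 0.

### Linear stability.

For 0 ≤ σ ≤ 1, let $Q_\sigma$ be the Hermitian version of Q, integrated over [0, π], on functions with $y(t+\pi)=-e^{i\pi\sigma}y(t)$. Its kernel is the eigenspace of the half-period monodromy for the multiplier $-e^{i\pi\sigma}$.

For σ = 0 this space splits into sine and cosine types. By (a)–(c), Q₀ has one negative direction, and its kernel is spanned by $\dot u$. The form Q₁ is negative on constants, so $Q_\sigma$ has at least N−1 negative directions for σ near 1.

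We now follow the zero eigenvalue of Q₀. The substitution $y=e^{i\sigma t}\tilde y$ gives the operator

$$\mathcal L-2i\sigma K^{-1}\partial_t+\sigma^2K^{-1},\qquad \mathcal L=-K^{-1}\partial_t^2-W,$$

projected on $\mathcal X$. Differentiation of (3) gives $\mathcal L\,\partial_\Omega(\Omega u)=2K^{-1}\ddot u$. By second-order perturbation theory, the eigenvalue equals $\sigma^2B/(\dot u,\dot u)+o(\sigma^2)$, where

$$B=(\dot u,K^{-1}\dot u)-4(K^{-1}\ddot u,\mathcal L^{-1}K^{-1}\ddot u)=\frac1{\Omega^{2}}\frac{d}{d\Omega}\big[\Omega^3(\dot u,K^{-1}\dot u)\big].$$

Here (·,·) is the scalar product on [0, π]. The bracket is π times the action J of the orbit, and dE = Ω dJ.

Suppose that dE/dΩ > 0. Then $Q_\sigma$ has just one negative direction for small σ > 0. So at least N−2 multipliers lie on an open half of the unit circle. Together with their conjugates and the trivial double multiplier −1, these are all the 2(N−1) multipliers. *The mode is therefore elliptic wherever dE/dΩ > 0.*

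### Spatial localization of the mode.

All constants in this subsection are absolute, and the bond energies are scaled by Ω⁻⁴.

Put $F_j=\mu u_j+u_j^3$. The momenta vanish at t = π/2, so

$$|p_j(t)|=\int_t^{\pi/2}(F_j+F_{j-1})\,dt',\qquad 1\le j\le m+1,$$

and $|p_{1-j}|=|p_j|$. For t < π/2 these quantities decrease strictly with j. For t > 0 the same is true of $u_0,\dots,u_m$. Hence (1) holds along the whole orbit. We also obtain $e_j\le CU_{|j|-1}^2$ for j ≠ 0.

Moreover $\mathcal E\asymp\sum U_j^2$. The lower bound follows from the kinetic energy at t = 0, because $\dot u_j(0)\ge2U_j/\pi$.

Put Γ = 1 − 4μ. We need two estimates.

*First estimate.* Let 1 ≤ k ≤ m−1. Take $f_j=\sin(\pi j/(k+1))$ for |j| ≤ k, and $f_j=0$ on the other bonds. Then $(Kf)_j=\kappa f_j$ for |j| ≤ k, where $\kappa=4\cos^2(\pi/(2k+2))$. Concavity gives

$$\int u_j^2\sin^2t\ge\Big(\frac13+\frac2{\pi^2}\Big)U_j^2\int\sin^2t\ge\frac12U_j^2\int\sin^2t .$$

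Property (b), applied to $y=Kf\sin t$, yields $\mu+\frac32U_k^2\le1/\kappa$. Since $\tan(\pi/(2k+2))\le\pi/(2k)$, we get

$$6U_k^2\le\Gamma+\pi^2/(4k^2). \tag{8}$$

*Second estimate.* Let 2 ≤ n ≤ N. Take $f_j=\cos(\pi j/n)$ for |j| ≤ n/2, and $f_j=0$ on the other bonds. By (7), $v_j\ge\mu(Kv)_j+v_j^3$. Multiply by $f_j^2/v_j$ and sum, using

$$\sum f_j^2(Kv)_j/v_j\ge\langle f,Kf\rangle\ge4\cos^2(\pi/2n)\,\langle f,f\rangle.$$

This gives $\sum v_j^2f_j^2\le(\Gamma+\pi^2/n^2)\langle f,f\rangle$. Since $U_j$ decreases with |j|,

$$\sum_{|j|\le\min(n,m)}U_j^2\le C\big(n\max(\Gamma,0)+1/n\big). \tag{9}$$

Let $\ell=\min(N,\Gamma^{-1/2})$, with ℓ = N if Γ ≤ 0. We claim that

$$\sum_{|j|\ge L}e_j\le C\mathcal Ee^{-cL/\ell},\qquad \mathcal E\le C/\ell. \tag{10}$$

Suppose first that Γ > 0 and $n=\lceil\pi/\sqrt\Gamma\rceil\le m-1$, so that n ≍ ℓ. By (8), $4(\mu+U_j^2)\le1-\Gamma/6$ for n ≤ j ≤ m. Then (7) gives

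$$v_j\le\tfrac14(1-\Gamma/6)(v_{j-1}+2v_j+v_{j+1}),\qquad n<j\le m,$$

where $v_{m+1}$ may be replaced by 0. By the maximum principle, $v_j\le v_ne^{-\alpha(j-n)}$ with $\tanh(\alpha/2)=\sqrt{\Gamma/6}$. Together with $nU_n^2\le C\mathcal E$ and (9), this proves (10).

In the remaining case ℓ ≍ N. The first bound in (10) is then trivial, and the second is (9) with n = N.

Finally, if Γ > 1/2 then ℓ < 2. If Γ ≤ 1/2 then Ω² ≤ 8, so E ≤ C/ℓ. In both cases min(1, E) ≤ C/ℓ. *Thus the mode satisfies (1) and (2) at every energy.*

## 2. Invariant tori and confinement of energy

Let $\mathcal P_\mu$ be the half-period Poincaré map of the mode on its energy surface, followed by the sign change (q, p) → (−q, −p). In the scaled variables it is a symplectic map of dimension 2(N−2), analytic in μ on [0, μ₁).

We use the following form of the KAM theorem [18]. Suppose that an elliptic fixed point of an analytic symplectic map has multipliers $\rho_i^{\pm1}$ with $\prod\rho_i^{k_i}\ne1$ whenever $0<\sum|k_i|\le4$. Suppose also that its Birkhoff twist matrix is nondegenerate. Then Lagrangian invariant tori fill a set of positive measure in every neighbourhood of the point.

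We show that neither condition fails identically in μ. Constants may now depend on N.

### The purely quartic limit.

Consider the compact convex set of $x\in\mathcal C$ with

$$x_0=1,\qquad x_1\le0.59,\qquad x_2\le0.15x_1,\qquad x_{j+1}\le0.004x_j\quad(2\le j<m).$$

It contains (1, ½, 0, …). For $x'=Kx^3$ and $z=x_1^3\le0.2054$ we have

$$\frac{x_1'}{x_0'}\le\frac{1+2.004z}{2+2z}<0.59,\qquad \frac{x_2'}{x_1'}\le\frac{1.007z}{1+2z}<0.15 .$$

For 2 ≤ j < m we have $x_{j+1}'\le1.001x_j^3$ and $x_j'\ge x_{j-1}^3$. So $x\mapsto x'/x_0'$ maps the set into itself and has a fixed point. After rescaling, $x=Kx^3$, and the ratios $\tau_j=x_{j+1}/x_j$ (j < m) satisfy

$$\tau_0\le0.59,\qquad\tau_1\le0.15,\qquad\tau_j\le1.001\,\tau_{j-1}^3\quad(j\ge2).$$

By uniqueness, the mode at μ = 0 is $u=x\chi(t)$, where $\ddot\chi=-\chi^3$. The variational equation splits into the equations $\ddot y+3\lambda\chi^2y=0$, where λ runs over the eigenvalues of $K\operatorname{diag}(x_j^2)$ on $\mathcal X$.

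The eigenvalue 1 gives the trivial multipliers. Denote the others, in decreasing order, by $\lambda_1^+,\dots,\lambda_{m-1}^+$ (even) and $\lambda_1^-,\dots,\lambda_m^-$ (odd). By (b) and (c) they satisfy 0 < 3λ < 1. They thus lie in the first stability band and have multipliers $e^{\pm i\theta}$ with 0 < θ < π.

The Bloch variational principle reads

$$3\lambda=\min_{h>0}\frac{\int_0^\pi\dot h^2+\theta^2\big/\int_0^\pi h^{-2}}{\int_0^\pi\chi^2h^2},$$

where h is π-periodic. It shows that $\theta/\sqrt\lambda$ is nondecreasing in λ.

Next we bound the eigenvalues. In each parity class $K\operatorname{diag}(x_j^2)$ is similar to a Jacobi matrix. Apply Cauchy interlacing to the block of indices i ≤ j, and bound the inverse of that block by its trace. This gives

$$\frac1{\lambda_j^+}\le\sum_{i=0}^j\frac{j+1-i}{x_i^2},\qquad \frac1{\lambda_j^-}\le\frac j{j+1}\sum_{i=1}^j\frac{j+1-i}{x_i^2}. \tag{11}$$

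For upper bounds we take traces on complementary subspaces. In the even class we use the variables ξ of (c) with $\xi_1=\dots=\xi_j=0$. In the odd class we use the block i ≥ j. For j < m this gives

$$\lambda_j^+\le x_j^2+2\sum_{j<i\le m}x_i^2,\qquad\lambda_j^-\le2x_j^2+3\sum_{j<i\le m}x_i^2,\qquad\lambda_m^-\le3x_m^2 .$$

Consider the list $\sqrt{\lambda_1^-},\sqrt{\lambda_1^+},\sqrt{\lambda_2^-},\dots,\sqrt{\lambda_m^-}$. By the upper bounds, $\sqrt{\lambda_j^+}\le x_j(1+0.16\tau_j)$, and the entries after $\sqrt{\lambda_j^+}$ sum to at most $2.43\,\tau_jx_j$. Each entry exceeds the sum of all later ones, for the following reasons.

- By (11), $\sqrt{\lambda_j^+}\ge(1-0.59^2)x_j>2.43\,\tau_jx_j$.
- By (11), $\sqrt{\lambda_1^-}\ge\sqrt2\,x_1>(1+2.59\tau_1)x_1$.
- For 2 ≤ j < m, (11) gives $\lambda_j^-\ge(1+1/j)x_j^2/(1+2.1\tau_{j-1}^2)$. This exceeds $(1+2.59\tau_j)^2x_j^2$, because
$$(1+2.1\tau_{j-1}^2)(1+2.59\tau_j)^2\le1+3\tau_{j-1}^2<1+1/j .$$

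The angles θ inherit this property, since $\theta/\sqrt\lambda$ is nondecreasing. A signed sum of distinct angles is therefore nonzero and less than 2π in modulus. We have proved:

**(d)** *At μ = 0, no product of two or four multipliers of $\mathcal P_\mu$, taken from different reciprocal pairs, equals 1.*

### Interaction of conjugate modes at small energy.

We first need an arithmetic fact.

**(e)** *There is no integer relation $\sum_{a>0}k_a\omega_a=0$ with $\sum|k_a|$ equal to 2 or 4.*

The first case is clear. For the second, note that N is odd, so each $\pm\omega_a$ equals $2\operatorname{Im}\zeta$ for an N-th root of unity ζ ≠ 1. Suppose that $\zeta_1+\dots+\zeta_4$ is real, and let $S_1,\dots,S_4$ be the elementary symmetric functions of these roots.

The Galois automorphism ζ → ζ² shows that $\sum\zeta_i^2$ is real, so S₂ is real. Since $|\zeta_i|=1$, we have $S_3=S_4S_1$ and $S_2=S_4S_2$.

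If S₄ = 1, the roots form conjugate pairs, and the relation is trivial. Otherwise S₂ = 0, so the automorphism sends S₁ to S₁². It has finite order, so S₁ is 0 or 1. The $\zeta_i$ are then the roots of $z^4+S_4$ or of $(z-1)(z^3-S_4)$. Both are impossible, and (e) follows.

Introduce the amplitudes of travelling waves by $\hat s_a=(\omega_a/2N)^{1/2}(z_a+\bar z_{-a})$. For a > 0 put

$$J_a=|z_a|^2+|z_{-a}|^2,\qquad G_a=|z_a|^2-|z_{-a}|^2 .$$

These correspond to the occupation number and the exchange parameter of [1]. Write $J=J_1$, $G=G_1$, and let $\phi=\frac12\arg(z_1\bar z_{-1})$ be the angle conjugate to G. Let w collect the $z_a$ with |a| ≥ 3.

Up to a large degree n, we remove all nonresonant monomials that are quartic or have degree at most three in w. The transformation can be chosen to commute with the shift and the reflection of the ring.

Only even degrees occur. A resonant monomial of degree at most three in w has |k₁| ≤ 2, hence $\sum|k_a|\le4$. By (e), every resonant monomial of the kinds considered commutes with all $J_a$. We obtain

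$$H=\sum_{a>0}\omega_aJ_a+Z_4+Z'+O(|w|^4|z|^2)+O(|z|^{n+1}), \tag{12}$$

$$Z_4=g\Big[4\Big(\sum_{a>0}\omega_aJ_a\Big)^2-\sum_{a>0}\omega_a^2(J_a^2+G_a^2)\Big],\qquad g=\frac3{16N}.$$

The polynomial Z′ begins at degree six, commutes with all $J_a$, and has degree zero or two in w. Shift invariance leaves only the following φ-dependent terms in Z′:

$$\gamma(J^2-G^2)^{N/2}\cos2N\phi+\sum_{a\ge3}2\operatorname{Re}\big[b_a(J,G)\,z_a\bar z_{-a}e^{-2id_a\phi}\big]+O(J^{N+1})+O(J^{(N+1)/2}|w|^2).$$

Here $d_a\equiv a \pmod N$ and $|d_a|<N/2$. Each $b_a$ is O(J²), and by reflection symmetry $b_a(J,0)$ is a real polynomial in J.

Without the last remainder in (12), the mode is the orbit G = φ = 0, w = 0. That remainder changes the orbit and the Taylor coefficients of $\mathcal P_\mu$ by a power of J that can be made arbitrarily high by the choice of n.

The multipliers of $\mathcal P_\mu$ are $e^{\pm i\pi\nu/\Omega}$ and $-e^{\pm i\pi\nu_a^\pm/\Omega}$ for a ≥ 3. The superscripts of $\nu_a^\pm$ denote parity. The frequency ν belongs to the odd pair (φ, G) and describes oscillations of the position of the energy maximum. From (12),

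$$\Omega=\omega_1(1+6g\omega_1J+\dots),\qquad \nu_a^\pm=\omega_a(1+8g\omega_1J+\dots), \tag{13}$$

$$\nu^2=8N^2g\omega_1^2\gamma J^N+O(J^{N+1}).$$

These quantities are analytic in the action J ≍ ε². For $\nu_a^\pm$ this holds because at J = 0 the multipliers are simple within each parity class.

We now show that γ > 0. Insert (6) into (4), and keep only the derivative terms and the quadruples used in (b). With Hardy's inequality we get, for odd y of sine type,

$$Q(y)\ge c\epsilon^{2N}\!\int\big(\sin^2t\,|\dot\psi|^2+\sin^4t\,|\psi|^2\big)\ge c'\epsilon^{2N-2}\|y\|_{L^2}^2 .$$

On odd functions of cosine type, first-order perturbation of $\cos t\,\sin(\pi j/N)$ gives the lowest eigenvalue $(\frac94-\frac34)\epsilon^2+O(\epsilon^4)$. Hence $Q(y)\ge c\epsilon^2\|y\|_{H^1}^2$ there.

In $Q_\sigma$ the term linear in σ only couples a sine part y₁ to a cosine part y₂. It is bounded by $C\sigma\|y_1\|_{L^2}\|y_2\|_{H^1}$. So $Q_\sigma$ is positive on odd functions for $\sigma<c\epsilon^N$. Since the mode is elliptic for small ε, this gives $\nu\ge cJ^{N/2}$. Therefore

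$$\gamma>0,\qquad \nu\asymp J^{N/2}. \tag{14}$$

### Absence of permanent resonances.

Suppose that a resonance of order at most four holds for all small J. It has the form

$$k_0\nu+\sum_{a\ge3}(k_a^+\nu_a^++k_a^-\nu_a^-)=k_1\Omega,\qquad k_1\equiv\sum(k_a^++k_a^-)\pmod2 .$$

Since N is odd, (14) shows that ν is not analytic in J. Hence k₀ = 0. The first two orders in (13) then give k₁ = 0 and $\sum(k_a^++k_a^-)\omega_a=0$. By (e), $k_a^-=-k_a^+$ for each a.

The resonance thus reduces to $\nu_a^+=\nu_a^-$ or to $\nu_a^+-\nu_a^-=\pm(\nu_b^+-\nu_b^-)$ with a ≠ b. In either case, a product of two or four multipliers from different reciprocal pairs equals 1.

Multiply the quantities $\prod\rho-1$ over all such choices of multipliers. The result is a symmetric function of the reciprocal pairs, so it is analytic in μ on [0, μ₁). It vanishes near μ₁, and hence at μ = 0. This contradicts (d).

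So no divisor $\prod\rho_i^{k_i}-1$ of order at most four vanishes identically. Each is analytic in $\sqrt J$, and is therefore bounded below by a fixed power of J for small J > 0. The product of all these divisors is analytic in μ on [0, μ₁) and nonzero near μ₁. Hence *resonances of order at most four occur at only finitely many μ.*

### The twist.

We compute the twist as J → 0. The lower bound on the divisors shows that, for large n, the last remainder in (12) changes it by o(1). The other remainder is of degree at least four in w and changes it by O(J). We omit both.

Fix J and put δ = J^{N/2}. Replace G by δG and w by $\sqrt\delta\,w$. Drop constants and the terms linear in the conserved $J_a$, and divide the Hamiltonian by δ². Up to o(1), together with all derivatives, we get

$$\gamma\cos2N\phi-g\omega_1^2G^2+\sum_{a\ge3}2\Lambda_a\operatorname{Re}\big(z_a\bar z_{-a}e^{-2id_a\phi}\big)+g\Big[4\Big(\sum_{a\ge3}\omega_aJ_a\Big)^2-\sum_{a\ge3}\omega_a^2(J_a^2+G_a^2)\Big],$$

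where $\Lambda_a=b_a(J,0)/J^{N/2}$. This scaling leaves the twist coefficients unchanged.

Since N/2 is not an integer, *each $\Lambda_a$ tends either to zero or to infinity.* If $\Lambda_a\to0$, we absorb its term in o(1) and put $d_a=0$. Then we make the canonical change

$$z_{\pm a}\to z_{\pm a}e^{\pm id_a\phi},\qquad G\to G-\sum d_aG_a .$$

The remaining terms with $\Lambda_a$ become $\Lambda_a(I_a^+-I_a^-)$, where $I_a^\pm=\frac12|z_a\pm z_{-a}|^2$. By reflection symmetry, the quadratic part in w is diagonal in these actions, including its o(1) terms.

All cubic terms commute with the $J_a$. Their divisors are therefore $\tilde\nu$, $3\tilde\nu$ and $\tilde\nu\pm2\Lambda_a+o(1)$, where $\tilde\nu=\nu/\delta$ has a positive limit. These divisors stay away from zero. The only cubic terms that are not o(1) are the terms $GG_a$ with $|\Lambda_a|\to\infty$, and their divisors tend to infinity. Hence the cubic terms contribute o(1) to the twist.

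It remains to average the quartic terms. The average of $G_a^2$ is $2I_a^+I_a^-$. The pendulum (φ, G), with action I₀, contributes $\frac12N^2g\omega_1^2I_0^2$. The entries involving J are the derivatives of the frequencies (13) and of ν. Let J₁ now denote the increment of J. The part of the Birkhoff normal form that is quadratic in the actions tends to

$$g\Big[\tfrac12N^2\omega_1^2I_0^2+4\Big(\sum_{a\ge1}\omega_aJ_a\Big)^2-\sum_{a\ge1}\omega_a^2J_a^2-\tfrac12\sum_{a\ge3}(\omega_a^2+d_a^2\omega_1^2)(J_a^2-D_a^2)\Big], \tag{15}$$

where $D_a=I_a^+-I_a^-$.

The twist matrix of $\mathcal P_\mu$ is proportional to the restriction of this form to the tangent plane of the energy level. In the limit that plane is $\sum_{a\ge1}\omega_aJ_a=0$. On it, (15) is negative definite in the $J_a$ and positive definite in I₀ and the $D_a$, with no cross terms. *The twist is therefore nondegenerate at all small energies.*

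### Perpetual confinement of energy.

Away from the finitely many resonant values of μ, the complex Birkhoff normal form of $\mathcal P_\mu$ is defined to third order, whether or not the fixed point is elliptic. Its twist determinant is a rational function of the multipliers and of the Taylor coefficients of the map. It is unchanged when reciprocal pairs are permuted. It is also unchanged when $\rho_i$ is exchanged with $\rho_i^{-1}$, because one row and one column then change sign.

The determinant is thus a meromorphic function of μ near [0, μ₁). It is finite and nonzero for real μ < μ₁ close to μ₁, so it has finitely many zeros and poles in [0, μ₁).

Exclude the energies corresponding to these values of μ and to the resonant values. Exclude also the critical values of E. For any other E > 0, choose a point of the branch with that energy and with dE/dΩ > 0. The mode there is elliptic, has no resonance of order at most four, and has nondegenerate twist.

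By the KAM theorem, every neighbourhood of the orbit in its energy surface contains a positive measure of invariant (N−1)-dimensional tori. The inequalities (1) are strict on the orbit, and so is (2) after C is doubled. They therefore hold in a neighbourhood of the orbit, and hence forever on the tori inside it. This proves Theorem A.

### The size of the localized excitation.

We finally prove Theorem B. Constants now depend only on C₀. We may assume that ℓ ≤ N and that ℓE is small, since otherwise there is nothing to prove.

Put $D^2=\sum(r_j+r_{j-1})^2$, and let ‖·‖ be the Euclidean norm. Summing the increments of $s_j|s_j|$ over one period, and using antiperiodicity, gives

$$\|r\|_\infty^2\le\|r\|\,D. \tag{16}$$

The function $\mathcal V=\sum_{|j|\le m}j\,r_j(p_j+p_{j+1})$ is bounded in time and satisfies

$$\dot{\mathcal V}=-\sum(p_j^2+r_jr_{j-1})+N(p_{m+1}^2+r_mr_{-m})+\sum_{|j|\le m} j\,r_j(r_{j+1}^3-r_{j-1}^3).$$

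By the hypothesis, $\sum j^2r_j^2\le C\ell^2E$. With (16), the last sum is therefore at most $C\ell ED^2$ in modulus. The middle term is at most $CNEe^{-m/\ell}$.

Let a bar denote the time average along a sequence of intervals, of length tending to infinity, for which the averages below converge. The virial theorem gives $\overline{\sum p_j^2}=\overline{\sum(r_j^2+r_j^4)}$. Hence the average of $\sum(p_j^2+r_jr_{j-1})$ is at least $\frac12\overline{D^2}$. Since ℓE is small,

$$\overline{D^2}\le CNEe^{-m/\ell}. \tag{17}$$

The virial theorem also gives $E\le C\,\overline{\|r\|^2}$. By (16) and the hypothesis, for every L ≥ 1,

$$\|r\|^2\le CL\sqrt E\,D+2C_0Ee^{-L/\ell}.$$

Taking L to be a large multiple of ℓ, we get $\overline{D^2}\ge cE/\ell^2$. Comparison with (17) gives $e^{m/\ell}\le CN^3$. Thus ℓ ≥ c₀N/log N, which proves Theorem B.

### Conclusion.

In an odd periodic β-FPU chain, the standing wave of the highest conjugate modes turns continuously into a discrete breather as the energy grows. At every energy, with finitely many possible exceptions, an orbit of this branch is surrounded by invariant tori of full dimension. The localization length is bounded by a constant times 1 + 1/(βE). It becomes shorter than the ring at energies of order 1/(βN), which is the scale predicted by the LPT theory.

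The result also describes what happens to the LPT G = 0 of the highest conjugate modes. In the averaged equations of [1], the rate of energy exchange vanishes on it. By (14), in the exact chain the lattice pins the standing wave to a bond, with a small but nonzero frequency of order E^{N/2}.

The result has three limits. We give no estimate of the measure of the tori, which may be very small for large N. We make no claim about the particular two-mode initial data of [1]. The proof also uses the oddness of N. In an even chain the localized branch starts from the π-mode at a finite energy, where the twist cannot be read off from the normal form at equilibrium. That case, including the constant 16π²/27, is not treated here.
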